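\documentclass[10pt,conference]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{cite,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{prb}[thm]{Problem}
\newtheorem{fct}[thm]{Fact}
\newtheorem{alg}[thm]{Algorithm}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\corank}{corank}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\mm}{\mathbf m}
\newcommand{\xx}{\mathbf x}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
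\newcommand{\cX}{\mathcal X}

\begin{document}

\title{Deciding Positivity of Multiplicities\\ of Lie Group Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized polynomial-time algorithm that decides whether an irreducible representation of a compact semisimple Lie group occurs in the tensor product of two others. The group is part of the input and the highest weights are written in binary. Up to the use of randomness, this proves Mulmuley's positivity conjecture for tensor products, including in types B and C, where saturation fails. The algorithm also handles the classical branching problems. It rests on a method for finding the generic rank of exponentially large block matrices by repeated doubling.

The same method decides which representations occur in the coordinate ring of the orbit closure of a given 3-tensor under the general linear groups of two of its factors, and it decides membership in the moment polytope of that orbit closure. It also places semistability of quiver representations and membership in Brascamp--Lieb polytopes in RP for weights written in binary.
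\end{abstract}

\section{Introduction}
\label{sec:intro}

Which irreducible representations occur when a representation of a Lie group is restricted to a subgroup? In physics the answer takes the form of selection rules. In mathematics it is the subject of Horn's problem and of the saturation theorem \cite{KT99}. In geometric complexity theory it is the raw material for obstructions \cite{Mul07}. For a \emph{fixed} pair of groups, Christandl, Doran and Walter showed that the multiplicities can be computed in polynomial time \cite{CDW12}. Once the groups are allowed to grow, computing them is $\#\mathbf P$-hard \cite{Nar06}, and the natural question is whether they vanish:

\begin{prb}[Positivity Problem]
\label{prb:main}
Given a homomorphism $f\colon H\to G$ of compact connected Lie groups and highest weights $\lambda$ and $\mu$ in binary, decide whether the multiplicity $m^\lambda_\mu$ of $V_{H,\mu}$ in $V_{G,\lambda}$ is positive.
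\end{prb}

Mulmuley conjectured that this can be done in polynomial time \cite{Mul07}. In full generality the problem has turned out to be $\mathbf{NP}$-hard, because it contains the positivity of Kronecker and plethysm coefficients \cite{IMW17,FI20}. The case that motivated the conjecture is that of tensor products. Our main result settles this case with a randomized algorithm. Recall that a problem is in $\RP$ if some randomized polynomial-time algorithm rejects every no-instance and accepts every yes-instance with probability at least $1/2$.

\begin{thm}
\label{thm:tensor}
The following problem is in $\RP$. Given the Cartan type of a simply connected compact Lie group $G$ and highest weights $\lambda,\mu,\nu$ in binary, decide whether $V_\nu$ occurs in $V_\lambda\otimes V_\mu$.
\end{thm}

In type A there is a deterministic algorithm, since the saturation theorem reduces the question to linear programming \cite{KT99,DM06,MNS12}. The recent proof of saturation for $\Spin(2\ell)$ \cite{OAI26}, together with the polytopes of Berenstein and Zelevinsky \cite{BZ01}, does the same for type D; we do not use it. In types B and C saturation holds only after doubling the weights \cite{KM08,BK10,Sam12}. For example, the defining representation of $\SO(5)$ does not occur in its own square, although the triple satisfies all linear and lattice conditions. For these two types the algorithm of \cite{MNS12} depends on a positivity conjecture from \cite{DM06}. To our knowledge no unconditional polynomial-time test was known, randomized or not.

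The method is not limited to tensor products. Call $f\colon H\to G$ \emph{elementary} if both groups are products of unitary, symplectic and special orthogonal groups, and if the defining representation of each factor of $G$ restricts to a direct sum of defining representations of factors of $H$, their duals, and trivial representations. Examples are diagonal embeddings with any number of factors, Levi subgroups, and the classical symmetric pairs such as $\SO(N)\subseteq\mathrm U(N)$. We take such an $f$ to be given by rational matrices that exhibit these decompositions.

\begin{thm}
\label{thm:branching}
Problem~\ref{prb:main} is in $\RP$ for elementary homomorphisms in which $H$ has a bounded number of orthogonal factors.
\end{thm}

Both theorems come from a result in linear algebra. Let $A_1,\dots,A_q$ be square integer matrices, each divided in the same way into blocks $A_c^{ab}$, and let $\mm=(m_a)$ be a vector of non-negative integers. Let $B_c^{ab}$ be an $m_a\times m_b$ matrix of indeterminates, and put
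\begin{equation}
\label{eq:big}
  \Omega=M-M^T,\qquad M=\Big(\sum_{c=1}^q A_c^{ab}\otimes B_c^{ab}\Big)_{a,b}.
\end{equation}
If $\mm$ is written in binary, then $\Omega$ has exponentially many rows and exponentially many indeterminates.

\begin{thm}
\label{thm:rank}
Given $A_1,\dots,A_q$, the block structure, and $\mm$ in binary, deciding whether $\Omega$ is non-singular is in $\RP$. The rank of $\Omega$ can be computed with bounded error in randomized polynomial time.
\end{thm}

The proof has three steps. First, we show that the generic corank differs by at most a polynomial amount from a homogeneous function of $\mm$ (Lemma~\ref{lem:def}). So if $\Omega$ is non-singular, the corank stays small when $\mm$ is repeatedly halved. Second, we show that any substitution with small corank can be improved to an optimal one by a perturbation of polynomial rank (Proposition~\ref{prp:perturb}). An optimal substitution for $\mm$ can therefore be built from two copies of an optimal one for $\lfloor\mm/2\rfloor$. Third, we choose the perturbations to be product vectors, so that the whole construction can be followed on a Schur complement of polynomial size (Algorithm~\ref{alg:main}).

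Several ingredients have predecessors. Determinants and Pfaffians of the shape \eqref{eq:big} are known to describe semi-invariants of quivers and of symmetric quivers \cite{DW00,SvdB01,LZ07,Sam12}. For weights in unary one can evaluate them at a random point, as Lov\'asz did for matchings \cite{Lov79}. Pak and Robichaux use a randomized rank test for Schubert coefficients \cite{PR25}. Lemma~\ref{lem:def} is a variant of a dimension count of Crawley-Boevey \cite{CB96}, and product vectors play a similar role in identity testing for read-once branching programs \cite{FS13}. What is new is the perturbation result and the doubling scheme, which remove the dependence on the magnitude of the weights.

\bigskip

We turn next to orbit closures. Let $0\ne T\in\QQ^{a}\otimes\QQ^{b}\otimes\QQ^{q}$, let $H=\GL_a\times\GL_b$ act on the first two factors, and let $X$ be the closure of the orbit of $[T]$ in projective space. Write $m_{X,k}(\lambda,\mu)$ for the multiplicity of $(V_\lambda\otimes V_\mu)^*$ in the degree-$k$ part of the coordinate ring of $X$. The moment polytope $\Delta_X$ is the closure of the set of points $(\lambda,\mu)/k$ with $m_{X,k}(\lambda,\mu)>0$.

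\begin{thm}
\label{thm:orbit}
With $T$ part of the input and all numbers in binary, both of the following problems are in $\RP$: deciding whether $m_{X,k}(\lambda,\mu)>0$, and deciding whether a given rational point lies in $\Delta_X$.
\end{thm}

The second problem is the feasibility question for operator scaling with prescribed marginals \cite{Fra18}. It is closely related to stability in the sense of King \cite{Kin94}. A representation $R$ of a quiver is \emph{$\theta$-semistable} if $\theta(\dim R)=0$ and $\theta(\dim U)\le0$ for all subrepresentations $U$.

\begin{thm}
\label{thm:king}
Given a rational representation $R$ of a finite quiver and an integer weight $\theta$ in binary, deciding $\theta$-semistability is in $\RP$. The maximum of $\theta(\dim U)$ over all subrepresentations can be computed with bounded error in randomized polynomial time.
\end{thm}

\begin{cor}
\label{cor:BL}
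Given surjective rational linear maps and rational exponents in binary, deciding whether the exponents lie in the Brascamp--Lieb polytope of the maps is in $\RP$.
\end{cor}

The general algorithms previously known for these problems take time polynomial in the magnitude of the weights, or in the common denominator of the exponents \cite{GGOW18,Fra18,Hus21,IOS25}. Obtaining a polynomial dependence on the bit length has been an open problem since \cite{GGOW18}; see also \cite{FSG23,IOS25}.

We do not obtain deterministic algorithms. They would follow from the usual derandomization hypothesis \cite{IW97}. For the first problem in Theorem~\ref{thm:orbit} an unconditional derandomization would imply circuit lower bounds \cite{KI04}, since the case $a=b$, $\lambda=\mu=(1^a)$ is the identity testing problem for symbolic determinants (cf.\ \cite{CK20}). Our method also does not apply to Kronecker polytopes \cite{BCMW17}, where all three factors of the tensor are acted on.

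\section{Preliminaries}
\label{sec:prelim}

We replace compact groups by their complexifications, which have the same representations. All vector spaces are complex unless stated otherwise. Our reference for the classical groups is \cite{GW09}. For $\Sp(E)$ and $\SO(E)$ of rank $\ell$ we use a basis $e_1,\dots,e_\ell,f_1,\dots,f_\ell$ of isotropic vectors with $\langle e_i,f_j\rangle=\delta_{ij}$ and $\langle e_i,e_j\rangle=\langle f_i,f_j\rangle=0$, together with one more vector if $\dim E$ is odd.

A \emph{top vector} of a $d$-dimensional subspace $F\subseteq W$ is a non-zero element of $\Lambda^dF\subseteq W^{\otimes d}$. Every irreducible representation of $\GL(E)$, $\Sp(E)$ or $\SO(E)$ is generated by a highest weight vector
\begin{equation}
\label{eq:hwv}
  w_\lambda=\bigotimes_j w_j,
\end{equation}
with one factor for each column of the Young diagram. Each $w_j$ is a top vector of a coordinate subspace $\langle e_1,\dots,e_d\rangle$. For $\SO(2\ell)$ one must also allow $\langle e_1,\dots,e_{\ell-1},f_\ell\rangle$. For $\GL(E)$ one must also allow the span of the last $d$ dual basis vectors in $E^*$. Only $O(\dim E)$ different subspaces appear, and the number of times each appears is read off from $\lambda$. The representation is spanned by the vectors $\exp(Y)w_\lambda$, where $Y$ ranges over the span of the negative root vectors.

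Let $A_1,\dots,A_q$ be bilinear forms on $W$. A \emph{complete contraction} is a linear form on $W^{\otimes D}$ obtained by splitting the $D$ factors into ordered pairs and applying one of the $A_c$ to each pair. We use the first fundamental theorem of invariant theory in the following form.

\begin{fct}[{\cite[Ch.~5]{GW09}}]
\label{fct:fft}
Let $H^+$ be a product of general linear, symplectic and full orthogonal groups. Let $W$ be a direct sum of defining representations, their duals, and trivial representations. For even $D$, the invariant linear forms on $W^{\otimes D}$ are spanned by complete contractions with invariant bilinear forms.
\end{fct}

The invariant bilinear forms are spanned by the evident pairings between summands of $W$. We also need the following result on spaces of matrices.

\begin{fct}[see \cite{IQS17}]
\label{fct:blowup}
Let $\mathcal S$ be a linear space of square matrices such that $\dim\mathcal SU\ge\dim U$ for all subspaces $U$. Then $\mathcal S\otimes\Mat_N$ contains an invertible matrix for some $N$.
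\end{fct}

Finally, a non-zero polynomial of degree $d$ vanishes at a random point of $\{1,\dots,S\}^e$ with probability at most $d/S$ \cite{Sch80}. Exponential degrees therefore cost only polynomially many random bits.

\subsection*{Patterns}

We now rewrite \eqref{eq:big} without coordinates. A \emph{pattern} consists of non-zero vector spaces $F_a$, indexed by finitely many \emph{types} $a$, and of bilinear forms $A_1,\dots,A_q$ on $F=\bigoplus_aF_a$. We put $d_a=\dim F_a$ and $n=\dim F$.

Given $\mm$, let $J$ be a set of \emph{columns} that contains $m_a$ columns of type $a$. Write $a(j)$ for the type of $j\in J$, and set
\[
  \cB=\bigoplus_{j\in J}F_{a(j)},\qquad \cM=(\CC^{J\times J})^q .
\]
Each $B=(B^c_{jl})\in\cM$ defines an alternating form on $\cB$,
\[
  \Omega_B(x,y)=\sum_{c,j,l}B^c_{jl}\big(A_c(x_j,y_l)-A_c(y_j,x_l)\big).
\]
Its matrix is \eqref{eq:big}. We denote the generic corank by
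\[
  \delta(\mm)=\min_{B\in\cM}\corank\Omega_B .
\]

Let $\Gamma=\prod_a\GL_{m_a}$ be the group of linear substitutions among columns of equal type. It acts on $\cB$, and $\Omega_B(\gamma x,\gamma y)=\Omega_{\gamma^TB\gamma}(x,y)$. Hence, for a tuple $\xx=(x^1,\dots,x^s)\in\cB^s$, the rank of the linear map
\begin{equation}
\label{eq:conditions}
  \rho_\xx\colon\cM\to(\cB^*)^s,\quad B\mapsto\big(\Omega_B(x^i,\cdot\,)\big)_{i\le s}
\end{equation}
depends only on the $\Gamma$-orbit of $\xx$.

\section{The Generic Corank}
\label{sec:corank}

For $U=\bigoplus_aU_a$ with $U_a\subseteq F_a$, let $N_a(U)\subseteq F_a^*$ be the span of the restrictions to $F_a$ of all the forms $A_c(u,\cdot\,)$ and $A_c(\cdot\,,u)$ with $u\in U$. The \emph{deficiency} is
\[
  \df(\mm)=\max_U\sum_am_a\big(\dim U_a-\dim N_a(U)\big).
\]
It is a non-negative integer, and $\df(N\mm)=N\df(\mm)$. The point of the next lemma is that the error term does not depend on $\mm$.

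\begin{lem}
\label{lem:def}
We have $\df(\mm)\le\delta(\mm)\le\df(\mm)+2n^2$.
\end{lem}
\begin{IEEEproof}
The $l$-th component of $\Omega_B(x,\cdot\,)$ is the linear form
\begin{equation}
\label{eq:component}
  \sum_{c,j}\big(B^c_{jl}A_c(x_j,\cdot\,)-B^c_{lj}A_c(\cdot\,,x_j)\big)\in F_{a(l)}^* .
\end{equation}
So $\Omega_B$ maps $\bigoplus_jU_{a(j)}$ into $\bigoplus_lN_{a(l)}(U)$. This gives the first inequality.

For the second we bound the dimension of
\[
  Z=\{(x,B)\in\cB\times\cM:\Omega_B(x,\cdot\,)=0\}.
\]
Given $x$, let $U_a$ be the span of the $x_j$ of type $a$, and put $s_a=\dim U_a$ and $t_a=\dim N_a(U)$. After applying an element of $\Gamma$, we may assume that the non-zero $x_j$ form a basis of $U$. Let $J_0$ be the set of their indices, so that $|J_0|\le n$.

For $l\notin J_0$, the form \eqref{eq:component} involves only the entries $B^c_{jl}$ and $B^c_{lj}$ with $j\in J_0$, and it ranges over all of $N_{a(l)}(U)$. Different $l\notin J_0$ involve disjoint sets of entries. Hence $\rho_x$ has rank at least $\sum_am_at_a-n^2$.

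The vectors $x$ with given numbers $s_a$ and $t_a$ form a constructible set of dimension at most $n^2+\sum_am_as_a$. There are finitely many such sets, so
\[
  \dim Z\le\dim\cM+\df(\mm)+2n^2 .
\]
On the other hand, every fiber of $Z\to\cM$ has dimension at least $\delta(\mm)$. Thus $\dim Z\ge\dim\cM+\delta(\mm)$.
\end{IEEEproof}

We now come to the main technical result. It says that a substitution with small corank is only a few elementary perturbations away from an optimal one, however large $\mm$ may be.

\begin{prp}
\label{prp:perturb}
Let $\cD\subseteq\cM$ be the image of a polynomial map $\varphi\colon\CC^e\to\cM$. Assume that $\cD$ is closed under scalar multiplication and spans $\cM$. Suppose that $\corank\Omega_{B_0}\le r$, and let $K=(r+1)(r^2n^2+1)$. Then there are $D_1,\dots,D_K\in\cD$ such that
\[
  \corank\Omega_{B_0+D_1+\dots+D_K}=\delta(\mm).
\]
\end{prp}
\begin{IEEEproof}
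For $\xi=(\xi_1,\dots,\xi_k)\in(\CC^e)^k$ put $B(\xi)=B_0+\sum_i\varphi(\xi_i)$. Let $s_k$ be the least corank of $\Omega_{B(\xi)}$, and let $P_k$ be the dense open set of those $\xi$ where it is attained. Since $0\in\cD$, we have $r\ge s_0\ge s_1\ge\dots\ge\delta(\mm)$. It suffices to find $k\le K$ with $s_k\le\delta(\mm)$. We may assume that $s_K\ge1$.

The kernels of the forms $\Omega_{B(\xi)}$ form a vector bundle over $P_k$, and its frame bundle is irreducible. Let $\cX_k\subseteq\cB^{s_k}$ be the Zariski closure of the set of all $\gamma\xx$, where $\gamma\in\Gamma$ and $\xx$ is a basis of one of these kernels. Then $\cX_k$ is irreducible and $\Gamma$-stable. If $s_k=s_{k+1}$, then $\cX_k\subseteq\cX_{k+1}$, again because $0\in\cD$.

\emph{The sequence must pause.} Fix $s\le r$. Let $\varpi$ be the projection of $\cB^s$ that keeps the first $\min(m_a,sd_a)$ columns of each type $a$ and sets the others to zero. Its image has dimension at most $\sum_a(sd_a)^2\le r^2n^2$. The columns of type $a$ of a tuple $\xx\in\cB^s$ are vectors in the space $F_a^s$, which has dimension $sd_a$. So every $\Gamma$-orbit meets the image of $\varpi$.

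Let $\cX\subseteq\cB^s$ be closed, irreducible and $\Gamma$-stable. As $\varpi$ is a limit of elements of $\Gamma$, we have $\varpi(\cX)=\cX\cap\operatorname{im}\varpi$. This set is closed and irreducible, and it determines $\cX=\Gamma\cdot\varpi(\cX)$. A strictly increasing chain of such varieties therefore has at most $r^2n^2+1$ members. By the choice of $K$, there is a $k<K$ with
\[
  s_k=s_{k+1}=:s\quad\text{and}\quad\cX_k=\cX_{k+1}=:\cX .
\]

\emph{At a pause the corank is generic.} Let $\cX^\circ$ be the set of smooth points $\xx\in\cX$ at which $x^1,\dots,x^s$ are linearly independent and the map \eqref{eq:conditions} has its maximal rank on $\cX$. This set is open, dense and $\Gamma$-stable. The incidence variety
\[
  \mathcal I=\{(\xx,B)\in\cX^\circ\times\cM:\rho_\xx(B)=0\}
\]
is a vector bundle over $\cX^\circ$, and hence smooth. Since $\cX^\circ$ is $\Gamma$-stable and open in $\cX_k$, there are $\xi\in P_k$ and a basis $\xx$ of the kernel of $\Omega_{B(\xi)}$ with $\xx\in\cX^\circ$. Put $B=B(\xi)$.

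Let $D\in\cD$. For every $\tau\in\CC$ the point $B+\tau D$ is of the form $B(\xi,\xi_{k+1})$, so its corank is at least $s_{k+1}=s$. The corank equals $s$ at $\tau=0$, and hence for all small $\tau$. We can thus extend $\xx$ to a holomorphic family $\xx(\tau)$ of bases of the kernels. These bases lie in $\cX_{k+1}=\cX$, and therefore in $\cX^\circ$ for small $\tau$. So $\tau\mapsto(\xx(\tau),B+\tau D)$ is a curve in $\mathcal I$.

It follows that the image of the differential of the projection $\mathcal I\to\cM$ at $(\xx,B)$ contains $\cD$. As $\cD$ spans $\cM$, the projection is a submersion at this point, and its image contains a neighborhood of $B$. On that neighborhood the corank is at least $s$. Hence $\delta(\mm)\ge s=s_k$.
\end{IEEEproof}

\section{Polynomial-Time Algorithm\\ for the Generic Rank}
\label{sec:algorithm}

In this section we prove Theorem~\ref{thm:rank}. Choose $L\ge1$ with $m_a<2^L$ for all $a$. Put $\mm^t=\lfloor\mm/2^{L-t}\rfloor$, so that $\mm^0=0$ and $\mm^L=\mm$. The corresponding sets of columns satisfy
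\[
  J^t=J^{t-1}\sqcup J^{t-1}\sqcup I^t ,
\]
where $I^t$ contains at most one column of each type.

Suppose that $\delta(\mm)=0$, so that $\df(\mm)=0$. Rounding down changes each $m_a/2^{L-t}$ by less than one, and $|\dim U_a-\dim N_a(U)|\le d_a$. Hence $\df(\mm^t)\le n$, and Lemma~\ref{lem:def} gives
\begin{equation}
\label{eq:small}
  \delta(\mm^t)\le3n^2\qquad(0\le t\le L).
\end{equation}
From now on $K$ is the number from Proposition~\ref{prp:perturb} for $r=7n^2$.

\subsection*{A Substitution with Few Parameters}

Let $P=[L]\times[K]\times[q]\times[2]$, where $[L]=\{1,\dots,L\}$. For each $\pi\in P$ and $t\in[L]$ we introduce parameters $\alpha^t_\pi,\beta^t_\pi\in\CC$ and $\zeta^t_\pi\in\CC^{I^t}$. Their total number is polynomial. Starting from the empty vector and the empty matrix, define $u^t_\pi\in\CC^{J^t}$ and $B^t=(B^{t,c})_c$ by
\begin{align*}
  u^t_\pi&=\big(\alpha^t_\pi u^{t-1}_\pi,\ \beta^t_\pi u^{t-1}_\pi,\ \zeta^t_\pi\big),\\
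  B^{t,c}&=\big(B^{t-1,c}\oplus B^{t-1,c}\oplus0\big)+\sum_{i=1}^Ku^t_{(t,i,c,1)}\big(u^t_{(t,i,c,2)}\big)^T .
\end{align*}

\begin{lem}
\label{lem:hit}
If $\delta(\mm)=0$, then for each $t$ some choice of the parameters gives $\corank\Omega_{B^t}=\delta(\mm^t)$.
\end{lem}
\begin{IEEEproof}
We use induction on $t$. The matrices $B^{t-1}$ depend only on parameters whose index $\pi$ has first entry less than $t$. Fix these so that the claim holds for $t-1$. By \eqref{eq:small}, the substitution $B_0=B^{t-1}\oplus B^{t-1}\oplus0$ has corank at most $6n^2+n\le7n^2$.

The parameters whose index has first entry $t$ are still free. The set of possible values of $u^t_\pi$ is closed under scalar multiplication, and it contains every standard basis vector. So the set $\cD$ of all tuples $(u_cv_c^T)_c$, with $u_c$ and $v_c$ taken from this set, satisfies the assumptions of Proposition~\ref{prp:perturb}. The claim follows.
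\end{IEEEproof}

\subsection*{Following the Construction on a Schur Complement}

The matrices $\Omega_{B^t}$ are too large to write down. We show that a small part of them suffices. In this subsection the parameters are fixed elements of an arbitrary field.

A \emph{bordered form} is an alternating form on a space $I\oplus O$. We call the coordinates of $I$ \emph{inner} and those of $O$ \emph{outer}. Two bordered forms with the same $O$ are \emph{equivalent} if they are related by a sequence of the following moves:
\begin{enumerate}
\item an invertible linear change of coordinates that leaves the outer coordinates unchanged (the new inner coordinates may depend on the outer ones);
\item adding or deleting a non-degenerate orthogonal summand that involves only inner coordinates.
\end{enumerate}
Both moves preserve the corank of the restriction to $I$, which we call the \emph{inner corank}.

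Every bordered form is equivalent to a \emph{reduced} one, in which $\dim I$ equals the inner corank. Indeed, let $I_1\subseteq I$ be a complement to the radical of the restriction to $I$. Then $I_1$ is non-degenerate, so a move of the first kind makes it an orthogonal summand, which can be deleted. This is a Schur complement and is computed by Gaussian elimination.

We write alternating forms using vector-valued coordinates. If $z,z'$ are $F$-valued linear functions and $y$ is an $F^*$-valued one, then $y\wedge z$ and $A_c(z\wedge z')$ denote the forms that send a pair $(v,v')$ to
\begin{gather*}
  \langle y(v),z(v')\rangle-\langle y(v'),z(v)\rangle\quad\text{and}\\
  A_c(z(v),z'(v'))-A_c(z(v'),z'(v)),
\end{gather*}
respectively. For $u\in\CC^J$ put $x(u)=\sum_ju_jx_j\in F$. A summand $uv^T$ of $B^c$ contributes $A_c(x(u)\wedge x(v))$ to $\Omega_B$.

Take $O=(F^*)^P$, with coordinates $\eta=(\eta_\pi)$, and define
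\[
  \Phi^t(x,\eta)=\Omega_{B^t}(x)+\sum_{\pi\in P}\eta_\pi\wedge x(u^t_\pi).
\]
The inner corank of $\Phi^t$ is the corank of $\Omega_{B^t}$.

For any bordered form $\Phi$ with this outer space we define a new bordered form $\mathcal E_t(\Phi)$. Its outer coordinates are $\eta$. Its inner coordinates are two copies $x',x''$ of those of $\Phi$, together with $x^+\in\bigoplus_{j\in I^t}F_{a(j)}$, $y\in(F^*)^P$ and $z\in F^P$. Writing $\alpha^ty=(\alpha^t_\pi y_\pi)_\pi$, and likewise $\beta^ty$, we set
\begin{align*}
  \mathcal E_t(\Phi)={}&\Phi(x',\alpha^ty)+\Phi(x'',\beta^ty)\\
  &+\sum_\pi y_\pi\wedge\big(x^+(\zeta^t_\pi)-z_\pi\big)+\sum_\pi\eta_\pi\wedge z_\pi\\
  &+\sum_{i,c}A_c\big(z_{(t,i,c,1)}\wedge z_{(t,i,c,2)}\big).
\end{align*}

\begin{lem}
\label{lem:update}
If $\Phi$ is equivalent to $\Phi^{t-1}$, then $\mathcal E_t(\Phi)$ is equivalent to $\Phi^t$.
\end{lem}
\begin{IEEEproof}
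The coordinates $x'$ and $x''$ appear only in the first two terms. So a move on $\Phi$ induces a move of the same kind on each copy, with $\alpha^ty$ or $\beta^ty$ in place of the outer coordinates. We may therefore assume that $\Phi=\Phi^{t-1}$.

Put $x=(x',x'',x^+)$. The terms that contain $y$ add up to $\sum_\pi y_\pi\wedge(x(u^t_\pi)-z_\pi)$. Substitute $z_\pi=x(u^t_\pi)+\tilde z_\pi$. The terms without $\tilde z$ then add up to $\Phi^t(x,\eta)$. The remaining terms can be written as $\sum_\pi(\ell_\pi-y_\pi)\wedge\tilde z_\pi$, where each $\ell_\pi$ is linear in $x$, $\eta$ and $\tilde z$. Replace $y_\pi$ by the coordinate $\tilde y_\pi=\ell_\pi-y_\pi$. This exhibits $\sum_\pi\tilde y_\pi\wedge\tilde z_\pi$ as a non-degenerate orthogonal summand in inner coordinates, which we delete.
\end{IEEEproof}

\begin{alg}
\label{alg:main}
Given a pattern with integer matrices and a vector $\mm$ in binary, the following procedure tests whether $\delta(\mm)=0$.
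\begin{enumerate}
\item Choose all parameters at random from $\{1,\dots,S\}$, and choose a random prime $p\le S'$. Work modulo $p$.
\item Let $\Phi$ be the zero form with no inner coordinates.
\item For $t=1,\dots,L$, replace $\Phi$ by a reduced form equivalent to $\mathcal E_t(\Phi)$. Reject if it has more than $3n^2$ inner coordinates.
\item Accept if and only if $\Phi$ has no inner coordinates.
\end{enumerate}
The bounds $S$ and $S'$ have polynomially many bits and are chosen below.
\end{alg}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:rank}]
Every matrix in the algorithm has at most $7n^2+3n|P|$ rows, so the running time is polynomial. By Lemma~\ref{lem:update}, the number of inner coordinates after round $t$ is the corank of $\Omega_{B^t}$ modulo $p$. If the algorithm accepts, then the integer matrix $\Omega_{B^L}$ is non-singular, and $\delta(\mm)=0$.

Conversely, let $\delta(\mm)=0$. By Lemma~\ref{lem:hit}, each $\Omega_{B^t}$ has a minor of cosize $\delta(\mm^t)$ that is a non-zero polynomial in the parameters. Let $\Pi$ be the product of these $L$ minors. Each matrix has at most $n2^L$ rows, and its entries have degree at most $2L$. So $\deg\Pi\le2L^2n2^L$. We take $S$ to be ten times this bound. Then the value of $\Pi$ is non-zero with probability at least $9/10$.

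All matrix entries are then integers of absolute value at most a number $E$ that has polynomially many bits. A non-zero value of $\Pi$ thus has at most $Q=Ln2^L\lceil\log_2(n2^LE)\rceil$ prime divisors. Take $S'=(100Q)^2$, so that there are at least $10Q$ primes up to $S'$. We can sample a uniformly random one by repeated trials and primality tests, and we reject in the event, of probability at most $1/10$, that polynomially many trials fail. With probability at least $1/2$ we therefore have $\Pi\not\equiv0\pmod p$. By \eqref{eq:small} the algorithm then accepts. This proves the first statement.

For the second, add to the pattern a one-dimensional type with $h$ columns. Add all the forms that pair its coordinate with a coordinate of $F$ or with itself. This borders $\Omega$ by $h$ rows and columns that are generic subject to skew-symmetry. Suppose that $h\equiv\dim\cB\pmod2$, and note that $\delta(\mm)\equiv\dim\cB\pmod 2$ as well.

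If $h<\delta(\mm)$, the bordered matrix is singular. If $h\ge\delta(\mm)$, it is generically non-singular: pair $\delta(\mm)$ of the new coordinates with the radical, and put a non-degenerate form on the others. So the first statement allows us to test whether $\delta(\mm)\le h$, and binary search finds $\delta(\mm)$.
\end{IEEEproof}

\begin{cor}
\label{cor:def}
Deciding whether $\df(\mm)=0$ is in $\RP$, and $\df(\mm)$ can be computed with bounded error in randomized polynomial time.
\end{cor}
\begin{IEEEproof}
Let $N=2n^2+2$. By Lemma~\ref{lem:def}, $\df(\mm)=\lfloor\delta(N\mm)/N\rfloor$. Moreover, $\df(\mm)=0$ if and only if $\delta(N\mm)\le2n^2$. This is a single instance of the bordered test above, with $h=2n^2$.
\end{IEEEproof}

\section{Multiplicities for the\\ Subgroup Restriction Problem}
\label{sec:branching}

We now connect patterns with representation theory. Let $W$ be a vector space with bilinear forms $A_1,\dots,A_q$, and let $F_a\subseteq W$ be subspaces. Pulling the forms back along $\bigoplus_aF_a\to W$ gives a pattern. For a column $j$, let $w_j$ be a top vector of $F_{a(j)}$.

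To deal with spin representations we allow one more piece of data. A type $a$ with $m_a=1$ may carry an alternating form $\kappa$ on $F_a$. We add $\kappa$, extended by zero, to the forms of the pattern. If $j$ is the column of this type, we put
\begin{equation}
\label{eq:pure}
  \phi_j=\sum_{h\ge0}\frac{\kappa^{h}}{h!}\,\lrcorner\,w_j\in\Lambda(W).
\end{equation}
For all other columns we put $\phi_j=w_j$.

\begin{lem}
\label{lem:contraction}
We have $\delta(\mm)=0$ if and only if some complete contraction with the forms $A_c$ is non-zero on some tensor product of homogeneous components of the $\phi_j$.
\end{lem}
\begin{IEEEproof}
Both conditions fail if $\dim\cB$ is odd, so let $\dim\cB=2k$. Regard $\Omega_B$ as an element of $\Lambda^2\cB^*$. It is a linear combination, with independent indeterminate coefficients, of the forms $\kappa$ and of the forms
\[
  \omega^c_{jl}=\sum_{e,e'}A_c(e,e')\;e^*_j\wedge e'^*_l .
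\]
Here $e$ and $e'$ run over bases of $F_{a(j)}$ and $F_{a(l)}$, and $e_j^*$ is the coordinate dual to $e$ in column $j$. The form $\Omega_B$ is non-singular if and only if its $k$-th exterior power is non-zero. Since two-forms commute, this holds generically if and only if some product of $k$ of these forms is non-zero on $\bigwedge_jw_j$.

Consider such a product. Its factors $\kappa$ contract into the corresponding $w_j$, and they leave a multiple of a homogeneous component of $\phi_j$. The product vanishes unless the remaining factors $\omega^c_{jl}$ mention each column exactly as often as the degree of the component left in that column. In that case, assign these mentions to the tensor slots of the column, and apply $A_c$ to the two slots assigned to $\omega^c_{jl}$. This defines a complete contraction.

Expanding in the bases, the value of the product and the value of this contraction are the same alternating sum, up to a non-zero constant. As the components of $\phi_j$ are antisymmetric tensors, the assignment of slots affects only the sign. Every complete contraction arises in this way.
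\end{IEEEproof}

A vector in a representation of a reductive group has a non-zero \emph{invariant component} if and only if some invariant linear form is non-zero on it.

\begin{prp}
\label{prp:invariant}
Let $H$ be a product of general linear, symplectic and boundedly many special orthogonal groups. Let $W$ be an explicitly given direct sum of defining, dual and trivial representations. Given rational data $F_a$ and $\kappa$ as above and $\mm$ in binary, it is in $\RP$ to decide whether $\bigotimes_j\phi_j$ has a non-zero $H$-invariant component.
\end{prp}
\begin{IEEEproof}
By enlarging $W$ we may assume that it contains a trivial summand and the defining representation $E_i$ of each orthogonal factor. Let $H^+$ be obtained from $H$ by replacing each $\SO(E_i)$ by $\Or(E_i)$. The $H$-invariants in a representation of $H^+$ decompose under the characters of $H^+/H$. These characters are products of the determinants $\Lambda^{\dim E_i}E_i$. So the $H$-invariant component is non-zero if and only if the $H^+$-invariant component becomes non-zero after we add one column $E_i$ for each $i$ in some set of orthogonal factors. We try all such sets.

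If $\dim\cB$ is now odd, we add one more column, spanned by an invariant vector. This does not affect the answer. Let the $A_c$ be the invariant pairings between summands of $W$. By Fact~\ref{fct:fft} and Lemma~\ref{lem:contraction}, the $H^+$-invariant component is non-zero if and only if $\delta(\mm)=0$. After clearing denominators, Theorem~\ref{thm:rank} applies.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:branching}]
Embed $H$ in $G'=G\times H$ by $(f,\mathrm{id})$, and let $V=V_{G,\lambda}\otimes V_{H,\mu}^*$. Then $m^\lambda_\mu=\dim V^H$. Let $W$ be the sum of the defining representations of the factors of $G'$ and of their duals. Since $f$ is elementary, $W$ is a representation of $H$ of the kind required in Proposition~\ref{prp:invariant}.

The irreducible $G'$-representation $V$ is spanned by the vectors $\exp(Y)w$, where $w=\bigotimes_jw_j$ is as in \eqref{eq:hwv} and $Y$ ranges over the span of the negative root vectors of $G'$. Thus $m^\lambda_\mu>0$ if and only if $\exp(Y)w$ has a non-zero invariant component for some $Y$.

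This component is a polynomial in $Y$ of degree at most $\dim W\cdot\dim\cB$, which is singly exponential in the size of the input. If it is not identically zero, then it is non-zero with high probability at a random integer point $Y$ with polynomially many bits. The vector $\exp(Y)w$ is a tensor product of top vectors of polynomially many different rational subspaces, each repeated a number of times that we know in binary. We apply Proposition~\ref{prp:invariant} to it, and repeat to raise the success probability above $1/2$.
\end{IEEEproof}

\section{Tensor Products}
\label{sec:tensor}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:tensor}]
The multiplicity is a product over the simple factors of $G$, so we may assume that $G$ is simple. The five exceptional groups are fixed groups and are covered by \cite{CDW12}. Type A is covered by \cite{KT99,MNS12}, and type C is a case of Theorem~\ref{thm:branching}. It remains to treat $G=\Spin(E)$, of rank $\ell$. After dualizing one weight, the task is to decide whether $V_\lambda\otimes V_\mu\otimes V_\nu$ contains an invariant.

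The coordinates of a weight are either all integers or all halves of odd integers. If all three weights are integral, we use Theorem~\ref{thm:branching} for $\SO(E)$. If one or three of them are half-integral, then the kernel of $\Spin(E)\to\SO(E)$ acts by $-1$, and there is no invariant. So assume that $\lambda$ and $\mu$ are half-integral and that $\nu$ is integral.

Write $\lambda=\lambda'+\sigma$ and $\mu=\mu'+\sigma'$. Here $\lambda'$ and $\mu'$ are dominant and integral, and $\sigma,\sigma'$ are highest weights of spin or half-spin representations, so they have the form $(\frac12,\dots,\frac12,\pm\frac12)$. Let $S$ be the full spinor module. Then $V_\lambda$ is generated by a highest weight vector $w_{\lambda'}\otimes s$, and $V_\mu$ by a \emph{lowest} weight vector $w^-_{\mu'}\otimes s'$, where $s,s'\in S$. The vector $w^-_{\mu'}$ is the image of $w_{\mu'}$ under the longest Weyl group element. It is again a product of top vectors of coordinate subspaces.

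The tensor product of a highest and a lowest weight vector generates $V_\lambda\otimes V_\mu$, because opposite pairs of Borel subgroups form a dense orbit. An invariant therefore exists if and only if, for some $Y$, the vector
\begin{equation}
\label{eq:spin}
  (s\otimes s')\otimes w_{\lambda'}\otimes w^-_{\mu'}\otimes\exp(Y)w_\nu
\end{equation}
has a non-zero invariant component. We claim that $s\otimes s'$ can be replaced by a multivector of the form \eqref{eq:pure}.

Consider the Clifford algebra with relations $vv'+v'v=\langle v,v'\rangle$. The module $S$ is self-dual, and $\End(S)$ is the Clifford algebra if $\dim E$ is even, and its even part if $\dim E$ is odd \cite[Ch.~6]{GW09}. This gives an equivariant embedding
\[
  S\otimes S\cong\End(S)\hookrightarrow\Lambda(E).
\]
The weight spaces of $S$ are lines, with weights $(\pm\frac12,\dots,\pm\frac12)$. The operator that corresponds to $s\otimes s'$ maps the line whose weight is minus that of $s'$ onto $\CC s$, and it kills the other lines. Both of these weights have the form $(\frac12,\dots,\frac12,\pm\frac12)$, with the plus sign if $\dim E$ is odd.

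Now $e_if_i$ and $f_ie_i$ are the projections onto the spaces where the $i$-th coordinate of the weight is $\frac12$ and $-\frac12$, respectively. The operators $e_i$ and $f_i$ raise and lower that coordinate. So our operator is a multiple of
\[
  \Big(\prod_{i<\ell}e_if_i\Big)\chi,\qquad\chi\in\{e_\ell f_\ell,\ f_\ell e_\ell,\ e_\ell,\ f_\ell\},
\]
where $\chi$ is determined by the two signs. Its image in $\Lambda(E)$ is a multiple of
\[
  \bigwedge_{i<\ell}\big(e_i\wedge f_i+\tfrac12\big)\wedge\chi',\qquad\chi'\in\{e_\ell\wedge f_\ell\pm\tfrac12,\ e_\ell,\ f_\ell\}.
\]
This has the form \eqref{eq:pure}. Take $F_a$ to be the span of the basis vectors that appear, and take $\kappa$ to be the sum of the terms $\pm\frac12e_i^*\wedge f_i^*$, one for each pair $e_i,f_i$ that appears, with the same signs as above. This proves the claim.

After this replacement the group acts on \eqref{eq:spin} through $\SO(E)$. We choose $Y$ at random, as in the proof of Theorem~\ref{thm:branching}, and apply Proposition~\ref{prp:invariant}.
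\end{IEEEproof}

\section{Orbit Closures and Moment Polytopes}
\label{sec:orbits}

Call a pattern \emph{bipartite} if its types split into two classes, with $F=F_+\oplus F_-$, and each $A_c$ is supported on $F_+\times F_-$. In this case $\Omega_B$ consists of an off-diagonal block $M_B$ and its negative transpose. As $B$ varies, $M_B$ ranges over a linear space $\mathcal S$. Replacing $\mm$ by $N\mm$ replaces $\mathcal S$ by $\mathcal S\otimes\Mat_N$.

\begin{IEEEproof}[Proof of Theorem~\ref{thm:orbit}]
We may assume that $\lambda$ and $\mu$ are partitions of $k$, since otherwise the multiplicity is zero. Let $W=(\CC^a)^*\oplus(\CC^b)^*$. The slices $T_1,\dots,T_q$ of $T$ are bilinear forms on $W$ that pair the first summand with the second.

The representation $(V_\lambda\otimes V_\mu)^*$ is generated by a tensor product $w$ of top vectors of coordinate subspaces of the two summands, with one factor for each column of $\lambda$ and of $\mu$. It is spanned by the vectors $\exp(Y)w$, where $Y$ ranges over the strictly triangular matrices opposite to the Borel subgroup that fixes $\CC w$. For each $Y$, the translated subspaces and the forms $T_c$ give a bipartite pattern. We write $\delta_Y$ and $\df_Y$ for its generic corank and its deficiency. Let $\mm$ count the columns of each height in $\lambda$ and in $\mu$.

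The degree-$k$ part of the coordinate ring of $X$ is dual to the span of $H\cdot T^{\otimes k}$. So $m_{X,k}(\lambda,\mu)>0$ if and only if $T^{\otimes k}\otimes\exp(Y)w$ has a non-zero $H$-invariant component for some $Y$.

By the first fundamental theorem for $\GL_a$ and $\GL_b$, the invariant forms are spanned by those of the following kind. Pair the first two legs of each copy of $T$ with two slots of $\exp(Y)w$, and evaluate a coordinate on its third leg. The values of these forms are precisely the complete contractions of $\exp(Y)w$ with the forms $T_c$. By Lemma~\ref{lem:contraction},
\begin{equation}
\label{eq:occurs}
  m_{X,k}(\lambda,\mu)>0\iff\delta_Y(\mm)=0\text{ for some }Y.
\end{equation}
The Pfaffian has singly exponential degree in $Y$. A random $Y$ and Theorem~\ref{thm:rank} therefore decide the first problem.

For the second problem, write the given point as $(\lambda,\mu)/k$. It lies in $\Delta_X$ if and only if $m_{X,Nk}(N\lambda,N\mu)>0$ for some $N\ge1$ \cite{Bri87}. By \eqref{eq:occurs}, this means that $\delta_Y(N\mm)=0$ for some $Y$ and $N$. We claim that this holds if and only if $\df_Y(\mm)=0$ for some $Y$.

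One direction is the first inequality of Lemma~\ref{lem:def}. Conversely, if $\df_Y(\mm)=0$, then $\delta_Y(N\mm)\le2n^2$ for all $N$. The matrices in $\mathcal S$ are square, since $|\lambda|=|\mu|$. A subspace $U$ with $\dim\mathcal SU<\dim U$ would force every element of $\mathcal S\otimes\Mat_N$ to have corank at least $N$. So there is no such subspace, and Fact~\ref{fct:blowup} gives an $N$ with $\delta_Y(N\mm)=0$. This proves the claim.

By the proof of Corollary~\ref{cor:def}, the condition $\df_Y(\mm)=0$ is the non-vanishing of one Pfaffian of singly exponential size. So we can again choose $Y$ at random, and then apply that corollary.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:king}]
We use the reduction to a bipartite quiver from \cite{Hus21}. The types are the vertices $v$ with $\theta_v\ne0$ and $R_v\ne0$. Put $F_v=R_v$ if $\theta_v>0$ and $F_v=R_v^*$ if $\theta_v<0$, and let $m_v=|\theta_v|$.

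For $\theta_v>0>\theta_{v'}$, consider the span of the maps $R_v\to R_{v'}$ given by paths in the quiver. Extending paths one arrow at a time, we find in polynomial time a basis of this span that consists of paths of polynomial length. Each basis element is a bilinear form on $F_v\times F_{v'}$. These forms define a bipartite pattern.

The expression that defines the deficiency is a sum of two terms, one depending only on $U_+\subseteq F_+$ and the other only on $U_-\subseteq F_-$. Let $\df_+$ and $\df_-$ be their maxima, so that $\df(\mm)=\df_++\df_-$.

For $\theta_{v'}<0$, the space $N_{v'}(U_+)$ is the component at $v'$ of the subrepresentation generated by $U_+$. Passing from $U_+$ to that subrepresentation can only enlarge the components with $\theta_v>0$. Conversely, every subrepresentation contains the one generated by its components with $\theta_v>0$. Hence
\[
  {\df}_+=\max_{U\subseteq R}\theta(\dim U).
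\]

Given $U_-$, let $U_+$ be the annihilator of $\bigoplus_vN_v(U_-)$. Then each $N_{v'}(U_+)$ annihilates $U_-$. Counting dimensions gives $\df_+\ge\theta(\dim R)+\df_-$. By symmetry $\df_-\ge-\theta(\dim R)+\df_+$. Therefore
\[
  \max_{U\subseteq R}\theta(\dim U)=\tfrac12\big(\df(\mm)+\theta(\dim R)\big),
\]
and both statements follow from Corollary~\ref{cor:def}.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Corollary~\ref{cor:BL}]
Let $L_i\colon\mathbb R^d\to\mathbb R^{d_i}$ be the maps and $p_i\ge0$ the exponents. By \cite{BCCT08}, the exponents lie in the Brascamp--Lieb polytope if and only if $\sum_ip_id_i=d$ and $\dim U\le\sum_ip_i\dim L_iU$ for all subspaces $U\subseteq\mathbb R^d$.

The function $\dim U-\sum_ip_i\dim L_iU$ is supermodular on complex subspaces. So it has a largest maximizer, and this maximizer is stable under complex conjugation. We may therefore test complex subspaces instead of real ones. After clearing denominators, the condition is semistability for the star quiver with weight $(1,-p_1,-p_2,\dots)$. Now apply Theorem~\ref{thm:king}.
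\end{IEEEproof}

\end{document}
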